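\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemm}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{rema}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cI}{\mathcal I}

\title[Locally product manifolds and higher rank]{Laplace eigenfunctions and damped waves on locally product manifolds and on spaces of higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a product of compact manifolds, quasimodes can avoid an open set and damped waves may decay only polynomially. We show that this obstruction is global and not local. Let $M$ be a compact irreducible quotient of $\mathbb H^2\times\mathbb H^2$, or of a product of any prime number of hyperbolic planes. Then each open set carries a fixed fraction of the mass of every Laplace eigenfunction and observes the Schr\"odinger equation. Moreover every nonzero smooth damping gives exponential energy decay, with an arbitrarily small loss of derivatives. The same holds on the quotients of $SL_p(\R)/SO(p)$ defined by division algebras of prime degree. This extends theorems of Dyatlov--Jin and Jin to manifolds which contain flats.
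\end{abstract}

\maketitle

\section{Notations and main results}

On a Riemannian product $M_1\times M_2$, a wave can travel along $M_1$ while it stays at rest in $M_2$. Burq and Zuily~\cite{BuZu} quantified the resulting concentration of quasimodes near $M_1\times\{q_0\}$ and deduced polynomial decay rates for damped waves. Here we consider manifolds which have the local geometry of a product but do not split, as well as other locally symmetric spaces of higher rank.

Let $G$ be a connected semisimple Lie group with trivial center and no compact factor. Let $K$ be a maximal compact subgroup and $\Gamma$ a torsion free cocompact lattice. We equip $M=\Gamma\backslash G/K$ with the metric given by the Killing form. A closed connected subgroup $G'\neq G$ is called \emph{exceptional} if it contains a nontrivial unipotent one-parameter subgroup and $G'\cap\Gamma$ is a lattice in $G'$. Throughout the paper we make one of the following two assumptions.
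\begin{itemize}
\item[(A)] $G=PSL_2(\R)^r$ with $r\ge2$, so that $G/K$ is a product of $r$ hyperbolic planes. The lattice is irreducible, that is, no finite cover of $M$ is a product. Finally, either $r$ is prime, or the trace field of $\Gamma$ has no subfield besides itself and $\mathbb Q$.
\item[(B)] There is no exceptional subgroup.
\end{itemize}
Assumption (A) covers all irreducible quotients of $\mathbb H^2\times\mathbb H^2$ and gives examples in every rank. Assumption (B) holds when $G=SL_p(\R)$, $p$ is an odd prime, and $\Gamma$ comes from a division algebra of degree $p$ over $\mathbb Q$. This follows from Borel's density theorem, since the proper connected $\mathbb Q$-subgroups are then tori~\cite{GG}.

Our first result is a lower bound for quasimodes.

\begin{theorem}\label{th1}
For every nonempty open set $\omega\subset M$ there are $C,h_0>0$ such that, if $0<h\le h_0$, $\psi\in H^2(M)$ and $(h^2\Delta+1)\psi=F$, then
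\begin{equation}\label{qm}
\|\psi\|_{L^2(M)}\le C\Big(\|\psi\|_{L^2(\omega)}+\frac{\log(1/h)}{h}\|F\|_{L^2(M)}\Big).
\end{equation}
\end{theorem}

With unique continuation for the low frequencies, this gives $\|\psi\|_{L^2(\omega)}\ge c_\omega\|\psi\|_{L^2(M)}$ for all eigenfunctions. It also gives, for every $T>0$,
$$\|u_0\|^2_{L^2(M)}\le C_T\int_0^T\|e^{it\Delta}u_0\|^2_{L^2(\omega)}\,dt .$$
Indeed, an estimate $\|\psi\|\le C\|\psi\|_{L^2(\omega)}+o(1)\|(\Delta+\lambda^2)\psi\|$ as $\lambda\to\infty$ implies observability in any time \cite{BuZw,Mi}.

Our second result concerns the damped wave equation
\begin{equation}\label{dw}
(\partial_t^2-\Delta+b\,\partial_t)u=0,\qquad (u,\partial_tu)|_{t=0}=(u_0,u_1),
\end{equation}
where $0\le b\in L^\infty(M)$, and its energy $E(u)(t)=\|\nabla u(t)\|_{L^2}^2+\|\partial_tu(t)\|_{L^2}^2$.

\begin{theorem}\label{th2}
\begin{enumerate}
\item If $b$ is smooth and not identically zero, then for every $s>0$ there are $C,c>0$ such that
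$$E(u)(t)^{1/2}\le Ce^{-ct}\big(\|u_0\|_{H^{1+s}}+\|u_1\|_{H^s}\big),\qquad t\ge0.$$
\item If $b$ is bounded below by a positive constant on some nonempty open set, then
$$E(u)(t)^{1/2}\le Ce^{-ct^{1/3}}\big(\|u_0\|_{H^2}+\|u_1\|_{H^1}\big),\qquad t\ge0.$$
\end{enumerate}
\end{theorem}

Exponential decay with $s=0$ requires the geometric control condition \cite{BLR}. Without that condition, the general rate is logarithmic \cite{Le}. For hyperbolic surfaces, Theorem~\ref{th1} is due to Dyatlov and Jin~\cite{DJ} and Theorem~\ref{th2}(1) to Jin~\cite{Jin}. Both rest on the fractal uncertainty principle of Bourgain and Dyatlov~\cite{BD}, and both were extended to Anosov surfaces in~\cite{DJN}. In higher dimension, Athreya, Dyatlov and Miller~\cite{ADM} studied complex hyperbolic manifolds, and Kim and Miller~\cite{KM} studied real ones with the help of Cohen's theorem~\cite{Co}. They proved that the support of a semiclassical measure contains the cosphere bundle of a compact totally geodesic submanifold. In rank one, assumption (B) excludes such proper submanifolds. All these works deal with Anosov flows.

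In higher rank, the results that we know of concern joint eigenfunctions of all invariant differential operators. Anantharaman and Silberman~\cite{AS} found a Haar component in their quantum limits for certain lattices in $SL_n(\R)$. Lindenstrauss~\cite{Li} proved equidistribution on products of hyperbolic planes, for functions which are in addition Hecke eigenfunctions. Such statements do not apply to general quasimodes of the Laplacian or to \eqref{dw}.

\begin{rema}
\begin{enumerate}
\item Irreducibility cannot be dropped. Let $M=M_1\times M_2$ and $\omega\subset M_1\times\omega_2$ with $\omega_2$ not dense. An eigenfunction of $M_1$ times a fixed function vanishing on $\omega_2$ satisfies $F=O(h^2)$, so \eqref{qm} fails. For $b$ supported in $\omega$ the decay is then at best $1/t$, as in \cite{BH}.
\item In higher rank $M$ contains compact flats, and in case (A) it may also contain infinitely many compact totally geodesic hyperbolic surfaces. The set $\omega$ is allowed to miss any finite number of these submanifolds.
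\item We do not treat every irreducible space. For composite $r$ and a general trace field there are larger exceptional subgroups, which our argument does not handle.
\end{enumerate}
\end{rema}

We follow the scheme of \cite{DJ}, and we apply the uncertainty principle in the fastest expanding directions, as in \cite{DJe,ADM}. In higher rank the expansion rates depend on the direction of propagation, and they cross. Where they are equal, the trapped set contains curves coming from totally geodesic surfaces, and it is not porous on lines in the sense of~\cite{Co}. We prove a one-step uncertainty estimate which tolerates an exceptional set (Proposition~\ref{step}), and we control that set by means of the curvature of these curves.

Section~\ref{s2} derives both theorems from a bound on long products of propagators and cutoffs. Section~\ref{s3} proves this bound, assuming two estimates of Euclidean harmonic analysis. These are established in Section~\ref{s4}.

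\section{From a propagator estimate to control and stabilization (Proof of Theorems~\ref{th1} and~\ref{th2})}\label{s2}

We write $\ell=\log(1/h)$, and $\|\cdot\|$ for $L^2$ norms and operator norms. We denote by $\Op$ a semiclassical quantization on $M$ (see \cite{Zw}) and by $\phi_t$ the Hamiltonian flow of $|\xi|^2/2$. We set
$$U(t)=e^{ith\Delta/2},\qquad U=U(1),\qquad \Sigma=\{1/2\le|\xi|\le2\},\qquad N=\lceil N_0\ell\rceil .$$
The constant $N_0$ depends only on $M$ and is fixed in \S\ref{s31}. The parameter $h$ is always small enough.

\begin{prop}\label{word}
For every $\delta>0$ there is $\beta>0$ with the following property. Let $a_1,\dots,a_N$ lie in a bounded subset $\mathcal A$ of $C^\infty(T^*M)$. Assume that $|a_j|\le1$, that $\supp a_j\subset\Sigma$, and that each $a_j$ vanishes above some ball of radius $\delta$ of $M$. Then
$$\|U\Op(a_N)\cdots U\Op(a_1)\|\le C_{\mathcal A}\,h^\beta .$$
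\end{prop}

A complex interpolation turns this into a bound for arbitrarily weak dampings.

\begin{lemm}\label{weak}
Let $\chi\in C^\infty(M;[0,1])$ be equal to $1$ on a nonempty open set. Let $B=\Op(a)+O(h)$ in operator norm, with $|a|\le1$ and $\supp a\subset\Sigma$. There is $\beta'>0$ such that
$$\|(UBe^{-\tau\chi})^N\|\le2h^{\beta'\tau},\qquad 0\le\tau\le1 .$$
\end{lemm}

\begin{proof}
Put $W(z)=(UBe^{-z\chi})^N$. Since $\|B\|\le1+O(h)$, we have $\|W(z)\|\le2$ for $\Re z\ge0$. Choose $\chi_0\in C^\infty(M;[0,1])$ supported in $\{\chi=1\}$, equal to $1$ on a ball of radius $\delta$ and to $0$ on another one. For $z$ in a compact subset of the right half plane,
$$Be^{-z\chi}=\Op\big(ae^{-z\chi}(1-\chi_0)\big)+e^{-z}\Op(a\chi_0)+O(h).$$
Expanding the power, Proposition~\ref{word} gives $\|W(z)\|\le Ch^\beta(1+e^{-\Re z})^N+CNh$. We may assume $\beta<1$. For a large fixed $z_0>2$ we obtain $\|W(z)\|\le2h^{\beta/2}$ on the disc $|z-z_0|\le1$.

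The function $\log(\|W(z)\|/2)$ is subharmonic and nonpositive in the right half plane. By the maximum principle, outside the disc it is at most
$$-\frac{\beta\ell}{2\log(2z_0+1)}\log\Big|\frac{z+z_0}{z-z_0}\Big| .$$
At $z=\tau$ the last logarithm is at least $2\tau/z_0$.
\end{proof}

Fix $\varphi\in C_0^\infty((1/4,4);[0,1])$ equal to $1$ near $1$.

\begin{proof}[Proof of Theorem~\ref{th1}]
Take $\chi$ supported in $\omega$, $B=\varphi(-h^2\Delta)$ and $V=UBe^{-\tau\chi}$. Then $\|V\|\le1$ and
$$\|V\psi-e^{-i/2h}\psi\|\le\tau\|\psi\|_{L^2(\omega)}+Ch^{-1}\|F\|.$$
Iterating $N$ times and using Lemma~\ref{weak}, we get
$$\|\psi\|\le2h^{\beta'\tau}\|\psi\|+N\tau\|\psi\|_{L^2(\omega)}+CNh^{-1}\|F\|.$$
The choice $\tau=2/(\beta'\ell)$ gives \eqref{qm}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th2}]
(1) Suppose that $(-\Delta-\lambda^2-i\lambda b)v=f$ with $\Re\lambda=1/h$ and $|\Im\lambda|\le\gamma\le1$. Multiplying by $h/2$, we find
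$$\Big(-\frac h2\Delta-\frac i2b\Big)v=\Big(\frac1{2h}+i\Im\lambda\Big)v+O(h)(\|v\|+\|f\|).$$
Hence $(1-\varphi(-h^2\Delta))v=O(h)(\|v\|+\|f\|)$. The contraction $V=e^{ih\Delta/2-b/2}\varphi(-h^2\Delta)$ therefore satisfies
$$Vv=\zeta v+O(h)(\|v\|+\|f\|),\qquad e^{-\gamma}\le|\zeta|\le e^\gamma .$$
By Egorov's theorem, $U^{-1}V$ has principal symbol $\varphi(|\xi|^2)\exp(-\frac12\int_0^1b\circ\phi_t\,dt)$. Take $\chi$ with support in $\{b>0\}$. For a small fixed $\tau>0$ we have $\tau\chi\le\frac12\int_0^1b\circ\phi_t\,dt$ on $\Sigma$. Thus $V=UBe^{-\tau\chi}$ with $B$ as in Lemma~\ref{weak}, and
$$e^{-\gamma N}\|v\|\le2h^{\beta'\tau}\|v\|+CNe^{\gamma N}h(\|v\|+\|f\|).$$
If $\gamma$ is small, this gives $\|v\|\le\|f\|$. Negative values of $\Re\lambda$ are treated by conjugation.

Consider the generator of \eqref{dw} on the energy space modulo constants. It has compact resolvent, and it has no imaginary eigenvalue by unique continuation. We have just shown that its resolvent is $O(|\lambda|)$ at infinity in a strip around the imaginary axis. Shifting the contour in the inverse Laplace transform gives exponential decay for data in $H^4\times H^3$. Interpolation with the bound $E(u)(t)\le E(u)(0)$ gives every $s>0$.

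(2) If $(-h^2\Delta-1+ihb)v=f$, then $h\|b^{1/2}v\|^2\le\|f\|\,\|v\|$. Theorem~\ref{th1} gives $\|v\|\le C\ell\|b^{1/2}v\|+C\ell h^{-1}\|f\|$, hence $\|v\|\le C\ell^2h^{-1}\|f\|$. So the resolvent of the generator is $O(\log^2|\lambda|)$ on the imaginary axis. By the theorem of Batty and Duyckaerts~\cite{BaDu}, such a bound implies the rate $e^{-ct^{1/3}}$ on the domain of the generator.
\end{proof}

\section{Long products of propagators (Proof of Proposition~\ref{word})}\label{s3}

We fix $\eta=10^{-2}$ and $\varepsilon=10^{-4}$. The class $S_\kappa$ consists of the symbols supported in a fixed compact set which satisfy $|\partial^\alpha a|\le C_\alpha h^{-\kappa|\alpha|}$. For $\kappa<1/2$ it has the usual calculus, with remainders $O(h^{1-2\kappa})$. All the exponents below depend only on $M$ and $\delta$.

\subsection{Reduction to a Euclidean problem}\label{s31}

Let $\mathfrak a^+$ be a closed Weyl chamber. A point of $T^*M$ can be written $[g,H]$ with $g\in\Gamma\backslash G$ and a unique $H\in\mathfrak a^+$, and $\phi_t[g,H]=[ge^{tH},H]$. Let $(E_i)$ be an orthogonal basis of the expanding nilpotent algebra $\mathfrak n$, made of root vectors of equal length. Thus $\mathrm{Ad}(e^{-tH})E_i=e^{\theta_i(H)t}E_i$ with $\theta_i(H)\ge0$. Let $\bar E_i$ be the opposite root vectors. In case (A), in the $i$-th factor,
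$$e^H=\begin{pmatrix}e^{-\theta_i/2}&0\\0&e^{\theta_i/2}\end{pmatrix},\qquad E_i=\begin{pmatrix}0&1\\0&0\end{pmatrix},\qquad \bar E_i=\begin{pmatrix}0&0\\1&0\end{pmatrix}.$$

The vector $H$ is a H\"older function of the invariant polynomials, and these are smooth first integrals of the flow. Hence $\Sigma$ has a partition of unity made of $O(\ell^C)$ invariant symbols, bounded in every $S_\kappa$ with $\kappa>0$, such that $H$ varies by $O(\ell^{-2})$ on the support of each. Their quantizations commute with $U$ and with the $\Op(a_j)$ up to $O(h^{1/2})$. At the cost of a factor $\ell^C$ and of an error $O(h^{1/3})$, we may therefore assume that all the $a_j$ are supported in $\{H=H^0+O(\ell^{-2})\}$. They are then bounded in every $S_\kappa$, $\kappa>0$.

Let $\Lambda=\max_i\theta_i(H^0)$, which is bounded above and below. Number the $E_i$ so that $\Lambda=\theta_1(H^0)$. From now on we measure time in the unit $1/\Lambda$, and we set
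$$H=H^0/\Lambda,\qquad\vartheta_i=\theta_i(H)\in[0,1],\qquad\Phi_t=\phi_{t/\Lambda},\qquad V(t)=U(t/\Lambda).$$
We label the symbols by $t\in\Lambda\mathbb Z$. The operator to be estimated has the same norm as the product $\mathcal W$ of the $V(-t)\Op(a_t)V(t)$, with later times on the left. We choose $N_0$ so that these times fill an interval of length at least $3\ell$.

Let $J=\{i:\vartheta_i>1/2\}$. The $E_i$ with $i\in J$ commute, since no rate exceeds $1$. For $x,y\in\R^J$ put
$$n(x)=\exp\sum x_iE_i,\qquad\bar n(y)=\exp\sum y_i\bar E_i,\qquad\Theta_t=\mathrm{diag}(e^{\vartheta_it})_{i\in J}.$$
Then $n(x)e^{tH}=e^{tH}n(\Theta_tx)$ and $\bar n(y)e^{-tH}=e^{-tH}\bar n(\Theta_ty)$.

Let $t_1=(\frac12+\varepsilon)\ell$. We take as origin of time any point of $\Lambda\mathbb Z$ such that $\mathcal W$ contains all the times $|t|\le t_1$. Given $\rho_0=[g,H']$ with $H'=H^0+O(\ell^{-2})$, define
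\begin{equation}\label{XY}
\begin{aligned}
X&=\big\{|x|\le h^{\frac12-2\eta}:\ \mathrm{dist}\big(\Phi_t[gn(x),H'],\supp a_t\big)\le h^{1/5}\text{ for }0<t\le t_1\big\},\\
Y_0&=\big\{|y|\le h^{\frac12-2\eta}:\ \mathrm{dist}\big(\Phi_t[g\bar n(y),H'],\supp a_t\big)\le h^{1/5}\text{ for }-t_1\le t\le0\big\},\\
Y&=\big\{\big(c_G\,\theta_i(H')y_i/h\big)_{i\in J}:\ y\in Y_0\big\}.
\end{aligned}
\end{equation}
Here $t$ runs over $\Lambda\mathbb Z$, and $c_G\ne0$ is the constant such that the symplectic product of $E_i$ and $\bar E_i$ is $c_G\theta_i(H')$. We write $1_Y(D)$ for the Fourier multiplier by $1_Y$ on $L^2(\R^J)$.

\begin{lemm}\label{red}
We have $\|\mathcal W\|\le C\sup_{\rho_0}\|1_X1_Y(D)\|+Ch^c$. This remains true if a bounded number of the $a_t$ are multiplied by symbols of $S_\varepsilon$ of modulus at most $1$.
\end{lemm}

\begin{proof}
In a parallel frame along the geodesic of $\rho_0$, the Jacobi equation is diagonal with constant coefficients. So $d\Phi_t$ preserves a symplectic splitting into the planes $\langle E_i,\bar E_i\rangle$, $i\in J$, and a complement. On these planes it is diagonal, with rates $\pm\theta_i(H')/\Lambda$. On the complement it is $O((1+|t|)e^{|t|/2})$ for $|t|\le\ell$.

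\emph{Step 1.} Take $s\in\Lambda\mathbb Z$ with $s=\eta\ell/4+O(1)$, and put
$$a_+=\prod_{0<t\le t_1}a_t\circ\Phi_{t-s},\qquad a_-=\prod_{-t_1\le t\le0}a_t\circ\Phi_{t+s}.$$
These symbols and their partial products are bounded in $S_\kappa$ with $\kappa=\frac12-\frac\eta5$. We discard the factors of $\mathcal W$ with $|t|>t_1$, whose total norm is bounded. By Egorov's theorem up to the Ehrenfest time \cite{BR,Zw}, what remains equals $\Op(a_+)V(2s)\Op(a_-)+O(h^c)$, up to unitary factors.

\emph{Step 2.} Let $\sum\chi_j^2=1$ near $\{H=H^0+O(\ell^{-2})\}$, where the $\chi_j\in S_{1/2-\eta}$ are supported in balls of radius $h^{1/2-\eta}$ with bounded overlap. Up to $O(h^\infty)$, our operator is the sum of the
$$T_j=\Op(a_+)V(s)\Op(\chi_j^2)V(s)\Op(a_-).$$
The operators $V(\pm s)\Op(\chi_j^2)V(\mp s)$ belong to the $S_\kappa$ calculus and are microlocalized in $\Phi_{\pm s}(\supp\chi_j)$. Thus $T_j^*T_k$ and $T_jT_k^*$ are $O(h^\infty)$ unless the two balls are neighbours. By the Cotlar--Stein lemma it suffices to bound a single $T_j$. Let $\rho_0$ be the center of its ball. We have
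$$T_j=\Op(a'_+)V(2s)\Op(a'_-)+O(h^c),\qquad a'_\pm=a_\pm\cdot(\chi_j\circ\Phi_{\mp s}).$$

\emph{Step 3.} Choose Darboux charts centered at the points $\Phi_t(\rho_0)$, obtained by translating one of them by $G$. We require that their differentials send $x_iE_i+y_i\bar E_i$ to $(x_i,c_G\theta_i(H')y_i)\in T^*\R$ for $i\in J$, and the complement to the remaining variables. We quantize these charts by microlocally unitary Fourier integral operators.

For $|t|\le s$, the image of the ball by $\Phi_t$ stays within $h^{1/2-2\eta}$ of the center of the chart. On functions microlocalized there, one step $U$ differs by $O(h^{1/2-6\eta})$ from a metaplectic quantization of its linear part. This is the standard quadratic approximation (see \cite{CR,NZ}): the cubic terms of the phase are $O(h^{3/2-6\eta})$. After $O(\ell)$ steps we may thus replace $V(2s)$ by the tensor product of a dilation of $\R^J$ and of a unitary operator in the remaining variables.

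In the charts we use the adjoint of the standard quantization, which costs $O(h^c)$. With this choice, $\Op(a'_+)=\Op(a'_+)1_{X_+}(x)$ and $\Op(a'_-)=1_{Y_-}(hD_x)\Op(a'_-)$. Here $X_+$ is the projection of $\supp a'_+$ on the position variables in $\R^J$, and $Y_-$ is the projection of $\supp a'_-$ on the dual variables. Carry these sets to time $0$ by the linearized flow, and call the results $X'$ and $Y'$. We get
$$\|T_j\|\le C\|1_{X'}1_{Y'}(hD)\|+Ch^c .$$

\emph{Step 4.} It remains to see that $X'\subset X$ and $Y'\subset hY$. The two inclusions are symmetric. A point $x\in X'$ comes from some $\rho\in\supp\chi_j$ such that $\Phi_t(\rho)\in\supp a_t$ for $0<t\le t_1$. The position coordinate of $\rho$ at time $0$ is $x+O(h^{1-3\eta})$.

Let $v_t$ be the displacement from $\Phi_t[gn(x),H']$ to $\Phi_t(\rho)$. Then $v_0=O(h^{1/2-\eta})$, and its components along the $E_i$, $i\in J$, are $O(h^{1-3\eta})$. We claim that $|v_t|\le h^{1/2-2\eta}e^{t/2}$ for $0\le t\le t_1$. If this holds at all earlier times, Duhamel's formula gives
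$$|v_t|\le C\ell h^{\frac12-\eta}e^{t/2}+Ch^{1-3\eta}e^t+C\ell^2h^{1-4\eta}e^t ,$$
where the last term accounts for the quadratic errors. This is smaller than the claimed bound, which therefore follows by induction. In particular $|v_t|\le h^{1/5}$, and $x\in X$.
\end{proof}

\subsection{The sets $X$ and $Y$}

We need some notation in case (A). For $m=(m_2,\dots,m_r)\in PGL_2(\R)^{r-1}$ and $g\in G$, consider the matrices
$$k_j(g)=g_j^{-1}m_jg_1,\qquad 2\le j\le r,$$
normalized to have determinant $\pm1$. Let $d_m(g)$, $u_m(g)$ and $l_m(g)$ be the largest modulus of their diagonal, upper right and lower left entries respectively. The group $\Gamma$ acts by $m_j\mapsto\gamma_jm_j\gamma_1^{-1}$. We call \emph{admissible} a finite union $\cM$ of closed discrete orbits. For such a family and any $C$, the number of $m\in\cM$ with $d_m,u_m,l_m\le C$ at $g$ is bounded uniformly in $g$, because $\Gamma$ is cocompact.

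\begin{lemm}\label{unip}
Let $\mathcal F\subset C(\Gamma\backslash G)$ be compact and let $\epsilon>0$. Consider the property
\begin{equation}\label{equi}
\Big|\frac1R\int_0^Rf(ge^{\sigma E})\,d\sigma-\int_{\Gamma\backslash G}f\Big|\le\epsilon\qquad\text{for all }f\in\mathcal F\text{ and }R\ge R_0 .
\end{equation}
\begin{enumerate}
\item There is $R_0$ such that \eqref{equi} holds for all $g$ and all unit vectors $E\in\mathfrak n$, provided in case (A) that one coordinate of $E$ vanishes.
\item In case (A) there are an admissible $\cM$ and a constant $C$ such that, for every $w$, the following is true for some $R_0$. Property \eqref{equi} holds for all unit $E$ and all $g$, unless some $m\in\cM$ satisfies $d_m(g),u_m(g)\le C$ and $l_m(g)\le e^{-w}$.
\end{enumerate}
\end{lemm}

\begin{proof}
We use the following theorem of Dani and Margulis \cite[Theorem 3]{DM}, for a fixed $E$ and a finite net in $\mathcal F$. There are finitely many exceptional subgroups $G'$, and compact subsets of the sets $\{g:ge^{\R E}g^{-1}\subset G'\}$, such that \eqref{equi} holds uniformly on any compact subset of $\Gamma\backslash G$ which avoids their images.

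We first show that in case (A) every exceptional subgroup has the form
\begin{equation}\label{diag}
G'=\{(g_1,m_2g_1m_2^{-1},\dots,m_rg_1m_r^{-1})\}.
\end{equation}
By Margulis' arithmeticity theorem \cite{Ma}, $\Gamma$ comes from a quaternion algebra $\mathcal B$ over a totally real field $F$. The factors of $G$ correspond to the real places where $\mathcal B$ splits. In particular $\Gamma$ injects into each factor. By the Borel density theorem, the Zariski closure of $\Gamma'=\Gamma\cap G'$ contains a unipotent subgroup. So $\Gamma'$ is not virtually solvable, since such subgroups of a cocompact lattice are virtually abelian and consist of semisimple elements. Hence $G'$ maps onto each factor. By Goursat's lemma, it is a product of twisted diagonals over the blocks of a partition of $\{1,\dots,r\}$.

Let $F_0\subset F$ be the invariant trace field of $\Gamma'$. Then $\mathcal B=\mathcal B_0\otimes_{F_0}F$ for a quaternion algebra $\mathcal B_0$ over $F_0$ (see \cite{MR}). Two split places lie in the same block exactly when they agree on $F_0$, and every place above a split place of $F_0$ is split. So each block has $[F:F_0]$ elements, and this number is not $1$. Under (A) there is therefore only one block, which proves \eqref{diag}. The orbit of $m$ is closed and discrete because $\Gamma G'$ is closed.

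The vectors $E$ in (1) thus lie in no conjugate of the Lie algebra of an exceptional subgroup. For each of them, \eqref{equi} holds uniformly in $g$ with $\epsilon/4$. For one fixed length $R$, it then holds with $\epsilon/2$ for all nearby vectors. Cutting into pieces, it holds with $\epsilon$ for these vectors and all large lengths. By compactness we obtain (1), and even its conclusion on a neighbourhood of this set of vectors.

The remaining unit vectors in case (A) are conjugate, by a compact set of diagonal matrices, to multiples of the $2^r$ vectors $\sum\pm E_i$. We apply the theorem to these, after enlarging $\mathcal F$. For the group \eqref{diag}, the inclusion $ge^{\R E}g^{-1}\subset G'$ forces $l_m(g)=0$. The functions $d_m$ and $u_m$ are bounded on compact sets. This gives (2).
\end{proof}

Put
$$\cI=\{t:|t-\ell/2|\le\varepsilon\ell/2\},\qquad Q_t=\Theta_t[-1,1]^J,\qquad\ell_i=(1-\vartheta_i)\ell ,$$
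and let $e_1$ be the first basis vector of $\R^J$.

\begin{lemm}\label{por}
\begin{enumerate}
\item There is $0<\nu\le1/8$ such that, for all $t\in\cI$ and $\xi\in\R^J$, one of the boxes $\xi+\sigma e_1+2\nu\prod_i[-e^{\ell_i},e^{\ell_i}]$, $|\sigma|\le1/4$, does not meet $\Theta_{-t}Y$.
\item For each integer $q\ge1$ there is $\mu$ such that, for $t\in\cI$, $x\in\R^J$ and $1/2\le|v|\le2$,
\begin{equation}\label{ray}
\big|\{\sigma\in[0,1]:\ x+\sigma\Theta_{-t}v\in X+Q_{-t-\mu}\}\big|\le2^{-q},
\end{equation}
provided in case (A) that $v$ has fewer than $r$ nonzero coordinates.
\item In case (A), for each $q$ there are an admissible $\cM_q$ and a constant $C_q$ with the following property. For every $w$ there are $\mu\ge\mu'\ge0$ such that \eqref{ray} holds for all $v$, unless some $m\in\cM_q$ satisfies $d_m,u_m\le C_q$ and $l_m\le e^{-w}$ at the point $gn(x)e^{(t+\mu')H}$.
\end{enumerate}
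\end{lemm}

\begin{proof}
Let $p_t$ be the center of the ball above which $a_t$ vanishes. By \eqref{XY}, for $x\in X$ and $0<t\le t_1$ the point $gn(x)e^{tH}$ projects outside $B(p_t,3\delta/4)$. The same is true of $g\bar n(y)e^{tH}$ for $y\in Y_0$ and $-t_1\le t\le0$.

(1) Lemma~\ref{unip}(1) applies equally to $\bar E_1$. So every orbit segment of $\bar E_1$ of some fixed length projects onto a $\delta/4$-dense subset of $M$. Consider the segment $\Theta_t(\xi+\sigma e_1)$, $|\sigma|\le1/4$, and write it in the variable $y$. For a suitable $t'=\ell-t+O(1)$ in $\Lambda\mathbb Z$, the map $y\mapsto g\bar n(y)e^{-t'H}$ sends it onto an orbit segment of at least that length. One of its points thus projects within $\delta/4$ of $p_{-t'}$. A box around this point, with sides $ce^{-\vartheta_it'}$ in the variable $y$, then misses $Y_0$. Since $h^{-1}e^{-\vartheta_i(\ell-t)}=e^{\ell_i+\vartheta_it}$, this is the claim.

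(2) and (3). For $t'\in\Lambda\mathbb Z$ consider
$$f(g)=\prod_{j=0}^{j_q}\big(1-\chi_j(ge^{j\Lambda H}K)\big).$$
Here $0\le\chi_j\le1$ is a bump function on $M$, equal to $1$ on $B(p_{t'+j\Lambda},\delta/4)$ and supported in the concentric ball of radius $\delta/2$. The lattice is irreducible under both assumptions. By the Howe--Moore theorem, the correlations between the factors tend to $0$, uniformly, as their indices move apart. By Chebyshev's inequality we can choose $j_q$ so that $\int f\le2^{-q-1}$. These functions $f$ can be taken in a compact set $\mathcal F$ independent of $h$ and $t'$.

We have $f(gn(x)e^{t'H})=1$ for $x\in X+Q_{-t'-C}$, with $C$ depending on $q$. The map $x\mapsto gn(x)e^{t'H}$ sends the segment in \eqref{ray} onto a unipotent orbit of length at least $ce^{(t'-t)/2}$. Take $\mu'$ large and $t'\in[t+\mu',t+\mu'+\Lambda]$, and apply Lemma~\ref{unip} with $\epsilon=2^{-q-1}$. Passing from $t'$ to $t+\mu'$ changes $d_m,u_m,l_m$ only by bounded factors.
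\end{proof}

\subsection{Three tools}

The next two propositions are proved in Section~\ref{s4}.

\begin{prop}\label{step}
Let $d\ge1$, $\nu>0$, and let $\mu(q)\ge q$ be a sequence of integers. There are $c_0>0$ and $k_0$ such that
$$\|1_X1_Y(D)\|\le1-c_0$$
whenever $X,Y\subset\R^d$ satisfy the following conditions.
\begin{itemize}
\item[(i)] Every unit cube contains a ball of radius $\nu$ which does not meet $Y$.
\item[(ii)] For all integers $q\ge1$ and $\mu(q)\le k\le k_0$ there is a set $Z_{k,q}$ with $\|1_{Z_{k,q}}1_Y(D)\|\le2^{-q}$ such that, for all $x\in X\setminus Z_{k,q}$ and all unit vectors $v$,
$$\big|\{\sigma\in[0,1]:\ \mathrm{dist}(x+\sigma e^kv,X)\le e^{k-\mu(q)}\}\big|\le2^{-q}.$$
\end{itemize}
\end{prop}

\begin{prop}\label{curve}
Let $\mathcal C\subset\R^2$ be the graph of a function $p$ on an interval of length at most $C_0$, with $|p'|\le C_0$ and $C_0^{-1}\le|p''|\le C_0$. Let $R\ge2$, and let $f$ be supported within distance $C_0/R$ of $\mathcal C$. If a set $E$ has density at most $\epsilon$ in every square of side $R^{1/2}$ parallel to the axes, then
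$$\int_E|\hat f|^2\le C\epsilon^{1/2}\log R\,\|f\|^2,$$
where $C$ depends only on $C_0$.
\end{prop}

The third tool combines gains obtained at different scales. For $E\subset\R^J$ and $a\le b$, put
$$\cN_{a,b}(E)=\|1_{E+Q_{-b}}1_{Y+Q_a}(D)\| .$$
This quantity dominates $\|1_E1_Y(D)\|$. It increases with $a$, decreases with $b$, and is subadditive in $E$. It does not change when $E$ is translated.

\begin{lemm}\label{sub}
For every $\gamma>0$ there is $w$ such that, for $a\le b$ and $b+w\le b'$,
$$\cN_{a,b'}(E)\le(1+\gamma)\,\cN_{a,b}(E)\,\cN_{b+w,b'}(E).$$
Moreover $\cN_{a,b'}(E)\le C\,\cN_{a,b}(E)\,\cN_{b,b'}(E)$ when $a+C\le b\le b'$.
\end{lemm}

\begin{proof}
Let $\phi\ge0$ be a Schwartz function of integral $1$ with spectrum in $Q_0$. Put
$$\chi(x)=\int1_{E+Q_{-b}}(x-\Theta_{2-b-w}z)\,\phi(z)\,dz .$$
For $w$ large, $\chi\ge(1+\gamma)^{-1}$ on $E+Q_{-b'}$. Let $f$ have spectrum in $Y+Q_a$. By Minkowski's inequality and translation invariance, $\|\chi f\|\le\cN_{a,b}(E)\|f\|$. Since $\chi f$ has spectrum in $Y+Q_{b+w}$, the first inequality follows. For the second one, apply the first with $b-w$ in place of $b$, and cover $Q_{w-b}$ by boundedly many translates of $Q_{-b}$.
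\end{proof}

\subsection{Proof of Proposition~\ref{word} in case (B), and in case (A) for unequal rates}\label{s34}

Let $\nu$ be as in Lemma~\ref{por}(1). Let $\mu(q)\ge q$ be an integer exceeding by at least $3$ the number $\mu$ of Lemma~\ref{por}(2). Proposition~\ref{step} provides $c_0$ and $k_0$, which we take valid for all $d\le\dim M$. In each dimension $d\le\dim M$, fix a window $\varphi\in C_0^\infty((-1,1)^d)$ of norm $1$. Choose $\ell_0>0$ so that the part of $\hat\varphi$ outside the cube of half side $\nu e^{\ell_0}$ has relative norm at most $c_0/2$. Put
$$I=\{i\in J:\ \ell_i<\ell_0\}.$$
In this subsection we assume (B), or (A) with $|I|<r$.

Fix $P$ with $Q_{-P}\subset\nu Q_0$. We claim that, if $[t-k_0,t]\subset\cI$,
\begin{equation}\label{gainA}
\cN_{t-P,t}(X)\le1-c_0/2 .
\end{equation}
After a dilation, the two sets in \eqref{gainA} become $X_t=\Theta_tX+Q_0$ and $Y_t=\Theta_{-t}Y+Q_{-P}$. Write $x=(x',x'')\in\R^I\times\R^{J\setminus I}$, and define subsets of $\R^I$ by
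\begin{align*}
X^z&=\{x':\ (x',x'')\in X_t\text{ for some }|x''-z|_\infty\le1\},\\
Y^\zeta&=\{\xi':\ (\xi',\xi'')\in Y_t\text{ for some }|\xi''-\zeta|_\infty\le\nu e^{\ell_0}\}.
\end{align*}
By Lemma~\ref{por}(1), the set $Y^\zeta$ satisfies condition (i) of Proposition~\ref{step}. On $\R^I$ we have $\Theta_k=e^k(1+o(1))$ for $k\le k_0$. So Lemma~\ref{por}(2), applied at time $t-k$, shows that $X^z$ satisfies (ii) with $Z_{k,q}=\emptyset$. Hence $\|1_{X^z}1_{Y^\zeta}(D')\|\le1-c_0$ for all $z$ and $\zeta$.

Now consider the isometry
$$\mathcal Tf(x';z,\zeta)=c\int f(x',x'')\varphi(x''-z)e^{-ix''\cdot\zeta}\,dx''.$$
If $f$ is supported in $X_t$, then $\mathcal Tf(\cdot\,;z,\zeta)$ is supported in $X^z$. If $f_1$ has spectrum in $Y_t$, then $\mathcal Tf_1(\cdot\,;z,\zeta)$ has spectrum in $Y^\zeta$, up to an error of total norm at most $\frac{c_0}2\|f_1\|$. Therefore
$$|\langle f,f_1\rangle|=|\langle\mathcal Tf,\mathcal Tf_1\rangle|\le(1-c_0/2)\|f\|\,\|f_1\|,$$
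which is \eqref{gainA}.

The interval $\cI$ contains $c\ell$ intervals $[t-P,t]$ separated by gaps of any fixed length $w$. Lemma~\ref{sub} with $\gamma=c_0/4$ gives $\|1_X1_Y(D)\|\le Ch^c$, and we conclude by Lemma~\ref{red}.

\subsection{Proof of Proposition~\ref{word} in case (A) for equal rates}

We now assume (A) and $\ell_i<\ell_0$ for all $1\le i\le r$. Constants may depend on $\ell_0$. For $|t|\le3\ell$, the box $Q_t$ is comparable to a ball of radius $e^t$. Moreover, up to factors in $[\Omega^{-1},\Omega]$ with $\Omega=2e^{3\ell_0}$,
\begin{equation}\label{evol}
d_m(ge^{tH})\asymp d_m(g),\qquad u_m(ge^{tH})\asymp e^tu_m(g),\qquad l_m(ge^{tH})\asymp e^{-t}l_m(g).
\end{equation}
The same holds with $H'/\Lambda$ in place of $H$. If $k_j(g)$ has entries $k_{11},k_{12},k_{21},k_{22}$, then
\begin{equation}\label{entries}
k_j(gn(x))=\begin{pmatrix}k_{11}-k_{21}x_j&\ k_{12}+k_{11}x_1-(k_{22}+k_{21}x_1)x_j\\ k_{21}&k_{22}+k_{21}x_1\end{pmatrix}.
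\end{equation}
In particular $l_m(gn(x))=l_m(g)$. We call $b(m)=\log l_m(g)$ the \emph{birth time} of $m$. For $b_2\le t$, let $Z_{\cM,C}(b_1,b_2;t)$ be the set of $x$ for which some $m\in\cM$ satisfies
$$b_1\le b(m)\le b_2,\qquad d_m(gn(x))\le C,\qquad u_m(gn(x))\le Ce^{-t}.$$
These sets shrink as $t$ increases. By \eqref{entries}, adding $Q_{-t}$ to one of them gives a subset of the same set with a larger $C$.

\begin{lemm}\label{young}
Let $\cM$ be admissible and $C>0$. For $b_1\le b_2\le t$ in $\cI$,
$$\cN_{b_1,t}\big(Z_{\cM,C}(b_1,b_2;t)\big)\le C'e^{-c(t-b_2)},$$
where $C'$ depends on $\cM$ and $C$, and $c>0$ does not.
\end{lemm}

\begin{proof}
By summing a geometric series we may assume $b_2\le b_1+1$. After a dilation we may assume $b_1=0$, and that $R=e^t$ is large. We localize to unit cubes by functions with spectrum in the unit ball whose squares have a bounded sum. This only replaces $Y+Q_0$ by a bounded neighbourhood $\widetilde Y$ of $Y$.

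If $m$ contributes to a given cube, then $d_m,u_m,l_m$ are bounded at its center. So only boundedly many $m$ contribute. Fix one of them, and choose $j$ with $|k_{21}|\asymp1$. On the corresponding set, the matrix \eqref{entries} has determinant $\pm1$, bounded entries and a small upper right entry. Hence $|k_{22}+k_{21}x_1|\asymp1$ and
$$|x_j-p(x_1)|\le C/R,\qquad p(x_1)=\frac{k_{12}+k_{11}x_1}{k_{22}+k_{21}x_1}.$$
We have $|p'|\asymp1$ and $|p''|=2|k_{21}|\,|k_{22}+k_{21}x_1|^{-3}\asymp1$. So $(x_1,x_j)$ lies within $C/R$ of one of at most two arcs of the kind allowed in Proposition~\ref{curve}.

By Lemma~\ref{por}(1), each segment parallel to $e_1$ with length between $C$ and $R^{1/2}$ contains a subsegment of proportional length which misses $\widetilde Y$. Iterating, $\widetilde Y$ has density at most $CR^{-c}$ on every such segment of length $R^{1/2}$. We take the Fourier transform in the variables other than $x_1$ and $x_j$, and apply Proposition~\ref{curve} for each value of the dual variables.
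\end{proof}

\subsubsection*{A gain on one block}
For each $q$, choose $w_q>\log\Omega$ so large that the bound of Lemma~\ref{young} for $(\cM_q,\Omega C_q)$ is at most $2^{-q}$ when $t-b_2\ge w_q-\log\Omega$. Let $\mu$ and $\mu'=\mu'_q$ be given by Lemma~\ref{por}(3) with $w=w_q$, and take an integer $\mu(q)\ge\max(\mu+3,q)$. Proposition~\ref{step} provides new constants $c_0$ and $k_0$. Put $\cM=\bigcup_{q\le k_0}\cM_q$, take $C_*$ large compared with the $\Omega C_q$ for $q\le k_0$, and write $Z=Z_{\cM,C_*}$.

We claim that, uniformly for $[t-2L,t]\subset\cI$ and $h\le h_0(L)$,
\begin{equation}\label{block}
\cN_{t-2L,t}(E)\longrightarrow0\quad\text{as }L\to\infty,\qquad\text{where }E=X\setminus Z(-\infty,t-2L;t-L).
\end{equation}
Let $P=\sqrt L$. Let $E'$ be the set of points of $E$ which belong to $Z(-\infty,t'-P;t')$ for some $t'\in[t-L,t]$. By the definition of $E$, the corresponding $m$ has $b(m)>t-2L$. Rounding $t'$ and applying Lemma~\ref{young}, we get
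$$\cN_{t-2L,t}(E')\le CLe^{-cP}.$$

Let $E''=E\setminus E'$ and $t'\in[t-L+k_0,t]$. We apply Proposition~\ref{step} to the sets $\Theta_{t'}E''+Q_0$ and $\Theta_{-t'}Y+Q_{-2P}$. Condition (i) follows from Lemma~\ref{por}(1). For (ii) we use Lemma~\ref{por}(3) at time $t'-k$. Put $t''=t'-k+\mu'_q$, which lies in $[t'-k_0,t']$. By \eqref{evol}, the required inequality can fail at a point of $E''+Q_{-t'}$ only if this point lies in
$$Z_{\cM_q,\Omega C_q}(-\infty,t''-w_q+\log\Omega;t'').$$
A nearby point belongs to $E''$, so the corresponding $m$ has $b(m)>t''-P\ge t'-2P$. We can thus take
$$Z_{k,q}=\Theta_{t'}Z_{\cM_q,\Omega C_q}(t'-2P,t''-w_q+\log\Omega;t''),$$
which satisfies the norm bound in (ii) by the choice of $w_q$. Hence $\cN_{t'-2P,t'}(E'')\le1-c_0$. Applying Lemma~\ref{sub} to about $L/(3P)$ such intervals, we obtain \eqref{block}.

\subsubsection*{A gain on many blocks}
Take $T\in\Lambda\mathbb Z$ with $T=\varepsilon\ell/10+O(1)$, and let $t_*=\ell/2+O(1)$. We claim that
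\begin{equation}\label{chain}
X\cap Z(-\infty,t_*-T;t_*+T)=\emptyset\quad\Longrightarrow\quad\|1_X1_Y(D)\|\le Ch^c .
\end{equation}
Put $\tau_i=t_*+2T-iL$ and
$$E_{i,2}=X\setminus Z(-\infty,\tau_{i+2};\tau_{i+1}),\qquad E_{i,p}=Z(\tau_{i+p},\tau_{i+p-1};\tau_{i+1})\quad(p\ge3).$$
Let $C$ be the constant in the second inequality of Lemma~\ref{sub}. By \eqref{block} and Lemma~\ref{young}, we can fix $L$ so that
$$C\,\cN_{\tau_{i+p},\tau_i}(E_{i,p})\le4^{-p}$$
for all $p\ge2$, as long as the times lie in $\cI$.

Let $i_0=\lfloor T/L\rfloor-1$. Under the assumption of \eqref{chain}, for each $i\le i_0$ every $x\in X$ belongs to some $E_{i,p}$ with $\tau_{i+p}\ge t_*-T-L$. Start from $i=0$, replace $i$ by $i+p$, and stop when the index exceeds $i_0$. This covers $X$ by intersections of sets $E_{i,p}$. At most $2^i$ of these intersections end at the index $i$. By Lemma~\ref{sub}, each of them contributes at most $4^{-i}$. The total is at most $2^{1-i_0}$, which proves \eqref{chain}.

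\subsubsection*{Choice of the origin of time}
The assumption of \eqref{chain} need not hold, so we split $\mathcal W$ further. On the supports of our symbols, a point $[g,H']$ determines $g\in\Gamma\backslash G$. For $C\ge1$ consider the sets
\begin{align*}
\mathcal O_1(C)&=\{\exists m\in\cM:\ d_m\le C,\ u_m\le Ce^{-T},\ l_m\le Ce^{-T}\},\\
\mathcal O_2(C)&=\{\exists m\in\cM:\ d_m\le C,\ u_m\le Ce^{-T},\ C^{-1}e^{-2T}\le l_m\le C\}.
\end{align*}
Put $K_1=\Omega C_*$ and $K_2=10\,\Omega^2K_1$. For $i=1,2$, the set $\mathcal O_i(2K_i)$ is at distance at least $ce^{-2T}$ from the complement of $\mathcal O_i(3K_i)$. So there is a cutoff $0\le\chi_i\le1$ in $S_\varepsilon$, equal to $1$ on the first set and supported in the second. Since $h^{1/5}\ll e^{-2T}$, a point within $h^{1/5}$ of $\supp\chi_i$ lies in $\mathcal O_i(4K_i)$. Likewise, a point within $h^{1/5}$ of $\supp(1-\chi_i)$ lies outside $\mathcal O_i(K_i)$.

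Choose an integer $j_0=O(1)$ with $(\frac12+\frac\varepsilon2)\ell\le j_0T\le t_1$. Select $2j_0+1$ times in $\Lambda\mathbb Z$, spaced by $T$, the last one being at distance $2.2\,\ell+O(1)$ from the beginning of $\mathcal W$. At each of these times we split the symbol using $1=\chi_2+(1-\chi_2)$. At the last one we also split it using $1=\chi_1+(1-\chi_1)$. This writes $\mathcal W$ as a sum of a bounded number of products. Each of them is of one of three types, and we bound it by Lemma~\ref{red} with a suitable origin of time.

\emph{Type 1: the product contains $1-\chi_1$.} Choose the origin so that this factor occurs at a time $t_*=\ell/2+O(1)$. If $x\in Z(-\infty,t_*-T;t_*+T)$, then by \eqref{evol} its orbit is in $\mathcal O_1(K_1)$ at time $t_*$, so $x\notin X$. Thus \eqref{chain} applies.

\emph{Type 2: the product contains a factor $\chi_2$.} Place this factor at a time $t_*=\ell/2+O(1)$. Then $X\subset Z_{\cM,C}(t_*-2T-C,t_*+C;t_*+T)$ for some $C$. Lemma~\ref{young} gives $\|1_X1_Y(D)\|\le C'e^{-cT}$.

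\emph{Type 3: the product contains $\chi_1$ and all the factors $1-\chi_2$.} Choose the origin so that the selected times are $jT$, $|j|\le j_0$. Let $x\in X$. Some $m$ satisfies the inequalities defining $\mathcal O_1(4K_1)$ at time $j_0T$. By \eqref{evol}, we have $d_m\le K_2$ and $u_m\le K_2e^{-T}$ at all the times $jT$.

Suppose that $l_m\le K_2$ at time $jT$, with $j\ge1$. The orbit is outside $\mathcal O_2(K_2)$ at that time, so in fact $l_m\le e^{-2T}$. Hence $l_m\le\Omega e^{-T}$ at time $(j-1)T$. By descending induction we find, at the point $gn(x)$,
$$d_m\le4\Omega K_1,\qquad u_m\le Ch^{\frac12+\frac\varepsilon2},\qquad l_m\le\Omega e^{-T}.$$
Since $|x|\le h^{1/2-2\eta}$, only boundedly many $m$ occur. We fix one of them and keep only the corresponding part of $X$.

Let $y\in Y_0$. At the point $g\bar n(y)$, the same $m$ satisfies $d_m\le5\Omega K_1$, $u_m\le h^{1/4}$ and $l_m\le1$. The same induction, from $j=0$ down to $j=-j_0$, gives $l_m\le1$ at time $-j_0T$. Therefore $l_m(g\bar n(y))\le Ch^{\frac12+\frac\varepsilon2}$.

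Let $k_{11},k_{12},k_{21},k_{22}$ be the entries of $k_2(g)$. They are bounded, and $|k_{11}k_{22}|=1+o(1)$. By \eqref{entries} and its analogue for $\bar n(y)$,
$$|k_{12}+k_{11}x_1-k_{22}x_2|\le Ch^{\frac12+\frac\varepsilon2}\ \text{ on }X,\qquad|k_{21}+k_{22}y_1-k_{11}y_2|\le Ch^{\frac12+\frac\varepsilon2}\ \text{ on }Y_0 .$$
So $X$ lies in a slab of width $Ch^{1/2+\varepsilon/2}$, and $Y$ lies in a slab of width $Ch^{-1/2+\varepsilon/2}$. With $\theta_i=\theta_i(H')$, their normal vectors in the first two variables are $(k_{11},-k_{22})$ and $(k_{22}/\theta_1,-k_{11}/\theta_2)$. Their scalar product is $k_{11}k_{22}(\theta_1^{-1}+\theta_2^{-1})$, which is bounded away from $0$. After a linear change of variables, the two slabs constrain a pair of conjugate coordinates. The one-dimensional Hilbert--Schmidt bound gives $\|1_X1_Y(D)\|\le Ch^{\varepsilon/2}$.

All three types are $O(h^c)$, and Proposition~\ref{word} is proved. \qed

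\section{Two uncertainty estimates (Proof of Propositions~\ref{step} and~\ref{curve})}\label{s4}

\subsection{Proof of Proposition~\ref{step}}

As in \cite{BD,HS,JM,Co}, we multiply by a damping function and then use unique continuation in a quasi-analytic class. The new point is that damping functions are constructed only around most points of $X$, as measured by the function under study.

We use Cohen's Beurling--Malliavin theorem \cite[Theorem 1.4]{Co}, which reads as follows. Let $\varpi\le0$ be a function on $\R^d$ which vanishes for $|x|\le2$ and satisfies
\begin{equation}\label{BM}
|\partial^\alpha\varpi(x)|\le C_0\langle x\rangle^{1-|\alpha|}\quad(|\alpha|\le3),\qquad\int_0^\infty\sup_{|x|=\rho}\int_{1/2}^2|\varpi(\sigma x)|\,d\sigma\,\frac{d\rho}{1+\rho^2}\le C_0 .
\end{equation}
Then there is $\psi\in L^2$ with spectrum in $B(0,\nu/4)$ such that $|\psi|\ge1/2$ on $B(0,r_0)$ and $|\psi|\le Ce^{c\varpi}$ everywhere. The positive constants $r_0,c,C$ depend only on $d$, $\nu$ and $C_0$.

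\emph{Step 1: a weight.} Choose integers $l_1<l_2<\cdots$ with $l_q\ge5\mu(q)$. Let $(s_k)_{k\ge0}$ run through the values $1,\frac12,\frac14,\dots$ in this order. Each value is taken once, except that $2^{-l_q}$ is taken $2^{l_q}$ times, on a set of indices $\mathcal K_q$. Then
$$\sum_{k\in\mathcal K_q}s_k=1,\qquad\sum_{k\notin\bigcup\mathcal K_q}s_k\le2,\qquad s_{k+1}\ge s_k/2 .$$
For $k\in\mathcal K_q$ we have $k\ge\mu(q)$ and $s_k\le e^{-3\mu(q)}$. Put $W_k=s_ke^k$, so that $W_{k+1}\ge\frac e2W_k$. Define $W(\rho)=W_k$ for $e^{k-2}<\rho\le e^{k-1}$, $k\ge1$, and $W(\rho)=W_0$ for smaller $\rho$.

\emph{Step 2: unique continuation.} Let $c>0$, and let $\mathcal H$ be a set containing a ball of radius $\nu/2$ in each unit cube. We claim that for every $\epsilon>0$ there is $C_\epsilon$, independent of $\mathcal H$, such that for all $f$ and $x_0$
\begin{equation}\label{uc}
\|f\|^2\le\epsilon\,\|e^{cW(|x-x_0|)}f\|^2+C_\epsilon\|\hat f\|^2_{L^2(\mathcal H)} .
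\end{equation}
We may take $x_0=0$. The sequence $M_n=\sup_\rho(1+\rho)^ne^{-cW(\rho)}$ is logarithmically convex. Since $W_k$ grows geometrically, $M_n\le(Ce^k)^n$ for $W_{k-1}<n\le W_k$. Thus $\sum M_n^{-1/n}\ge c'\sum_{k\ge C}s_k=\infty$. By the Denjoy--Carleman theorem, the class defined by $(M_n)$, or by any shift of this sequence, is quasi-analytic.

For a unit cube $Q$, put
$$[u]_Q^2=\sum_\alpha2^{-|\alpha|}M_{|\alpha|}^{-2}\|\partial^\alpha u\|_{L^2(Q)}^2 .$$
Summing over a tiling of $\R^d$ gives $\sum_Q[\hat f]_Q^2\le C\|e^{cW}f\|^2$. So \eqref{uc} follows from the inequality
$$\|u\|^2_{L^2(Q)}\le\epsilon[u]_Q^2+C_\epsilon\|u\|^2_{L^2(B)}$$
for all balls $B\subset Q$ of radius $\nu/2$. If this inequality failed, Rellich's theorem would produce $u\ne0$ with $[u]_Q<\infty$ which vanishes on a ball. By Sobolev's embedding, $u$ would belong to a quasi-analytic class, which is impossible.

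\emph{Step 3: good points.} Let $f$ be supported in $X$ with $\|f\|=1$. Put $f_1=1_Y(D)f$ and $\tau=\|f-f_1\|$. We must bound $\tau$ from below, and we may assume $\tau\le1/4$. Define
$$F=\sum_q\ \sum_{k\in\mathcal K_q,\ k\le k_0}s_k1_{Z_{k,q}},\qquad\mathcal G=X\cap\{F\le6\}.$$
By (ii), $\int F|f_1|^2\le\sum_q4^{-q}=1/3$. So $\|f_1\|_{L^2(\{F>6\})}\le1/4$, and $\|f\|_{L^2(\mathcal G)}\ge1/2$.

\emph{Step 4: damping functions.} Fix $x_0\in\mathcal G$. For $4\le k\le k_0$, choose a cutoff $0\le\chi_k\le1$ supported in $\{e^{k-3}\le|x|\le e^k\}$ and equal to $1$ on $(X-x_0)\cap\{e^{k-2}\le|x|\le e^{k-1}\}$. We do this in one of two ways.
\begin{itemize}
\item If $k\in\mathcal K_q$ and $x_0\notin Z_{k,q}$, we take $\chi_k$ supported within distance $e^{k-\mu(q)}$ of $X-x_0$, with $|\partial^\alpha\chi_k|\le C_\alpha e^{|\alpha|(\mu(q)-k)}$. We then set $p_k=2^{-q}$.
\item Otherwise we take a radial cutoff with $|\partial^\alpha\chi_k|\le C_\alpha e^{-|\alpha|k}$, and we set $p_k=1$.
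\end{itemize}
In both cases, each ray from the origin meets $\supp\chi_k$ in a set of length at most $p_ke^k$.

Let $\varpi=-\sum_kW_k\chi_k$. The derivative bounds in \eqref{BM} hold because $s_ke^{3\mu(q)}\le1$ on $\mathcal K_q$. The integral in \eqref{BM} is at most
$$C\sum_ks_kp_k\le C\Big(2+F(x_0)+\sum_q2^{-q}\Big)\le9C .$$
Thus $C_0$ depends only on $d$, and not on $k_0$ or $x_0$.

We multiply Cohen's function by a fixed Schwartz function with spectrum in $B(0,\nu/4)$ and modulus at least $1$ on $B(0,r_0)$, and we translate the product to $x_0$. This gives a function $\psi_{x_0}$ with spectrum in $B(0,\nu/2)$ such that
\begin{gather*}
|\psi_{x_0}|\ge1/2\ \text{ on }B(x_0,r_0),\qquad|\psi_{x_0}(x)|\le C\langle x-x_0\rangle^{-d-1}\ \text{ on }\R^d,\\
|\psi_{x_0}(x)|\le C\langle x-x_0\rangle^{-d-1}e^{-cW(|x-x_0|)}\ \text{ on }X\cap B(x_0,e^{k_0-1}).
\end{gather*}

\emph{Step 5: conclusion.} Let $\mathcal H$ be the union of the balls of condition (i), with their radii halved. The spectrum of $\psi_{x_0}f_1$ does not meet $\mathcal H$. So the Fourier transforms of $\psi_{x_0}f$ and of $\psi_{x_0}(f-f_1)$ agree on $\mathcal H$. Applying \eqref{uc} to the restriction of $\psi_{x_0}f$ to $B(x_0,e^{k_0-1})$, we get
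$$\|\psi_{x_0}f\|^2\le C\epsilon\,\|\langle x-x_0\rangle^{-d-1}f\|^2+C_\epsilon\|\psi_{x_0}(f-f_1)\|^2+C_\epsilon\|\psi_{x_0}f\|^2_{L^2(|x-x_0|>e^{k_0-1})}.$$
We sum over a maximal $r_0$-separated set of points $x_0\in\mathcal G$. By Step 3,
$$\tfrac1{16}\le\tfrac14\|f\|^2_{L^2(\mathcal G)}\le C\epsilon+C_\epsilon\big(\tau^2+e^{-k_0}\big),$$
with constants independent of $k_0$. Choosing first $\epsilon$ small and then $k_0$ large, we obtain $\tau\ge c_1>0$. Hence $\|1_Y(D)f\|^2\le1-c_1^2$. \qed

\subsection{Proof of Proposition~\ref{curve}}

Estimates of this kind are due to Wolff~\cite{Wo} and Erdo\u{g}an~\cite{Er}. The case that we need follows from the classical bilinear $L^2$ argument, which we include.

Divide $\mathcal C$ dyadically into arcs $\tau$ of length about $\alpha$, for $R^{-1/2}\le\alpha\le1$. Split $f$ accordingly into pieces $f_\tau$, with disjoint supports at each scale. A Whitney decomposition of $\mathcal C\times\mathcal C$ gives
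$$|\hat f|^2\le\sum_\alpha\ \sum_{(\tau,\tau')}|\hat f_\tau\,\hat f_{\tau'}| .$$
In the inner sum, the arcs have length about $\alpha$, and each arc occurs in boundedly many pairs. The distance between $\tau$ and $\tau'$ is $O(\alpha)$, and it is comparable to $\alpha$ except at the smallest scale.

Fix a pair. Tile the frequency plane by rectangles $\Pi$ with side $\alpha R$ in the direction tangent to $\tau$ and side $R$ in the normal direction. Choose functions $\phi_\Pi\ge1_\Pi$ with $\sum\phi_\Pi^2\le C$, whose inverse Fourier transforms are supported in a small multiple of the dual rectangle. Write $\phi_\Pi\hat f_\tau=\hat g_\tau$. Then $g_\tau$ is supported within $C/R$ of a slightly longer arc, and the same holds for $g_{\tau'}$.

For every $x$, the set $\supp g_\tau\cap(x-\supp g_{\tau'})$ has area at most $C\alpha^{-1}R^{-2}$. Indeed, the tangents of the two arcs make an angle comparable to $\alpha$, except at the smallest scale, where each support already has area $O(R^{-3/2})$. By the Cauchy--Schwarz inequality,
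$$\|\hat g_\tau\hat g_{\tau'}\|\le C\|g_\tau*g_{\tau'}\|\le C\alpha^{-1/2}R^{-1}\|g_\tau\|\,\|g_{\tau'}\| .$$
Both sides of $\Pi$ are at least $R^{1/2}$, so $|E\cap\Pi|\le C\epsilon\alpha R^2$. Consequently
$$\int_{E\cap\Pi}|\hat f_\tau\hat f_{\tau'}|\le C\epsilon^{1/2}\|\phi_\Pi\hat f_\tau\|\,\|\phi_\Pi\hat f_{\tau'}\| .$$
Summing over the rectangles, over the pairs, and over the $O(\log R)$ values of $\alpha$ completes the proof. \qed

\end{document}
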